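\documentclass[a4paper]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\bigskip}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Ballistic heat conduction in the Toda lattice\\ between two heat baths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the stationary heat current of the Toda lattice depends on its length. A chain of $N$ particles is held at pressure $P$, and its two end particles are coupled with friction $\gamma$ to Langevin baths at arbitrary temperatures $T_L\neq T_R$. We prove that the chain has a unique steady state, and that its heat current $\Phi_N$ is bounded above and below by constant multiples of $T_L-T_R$, independently of $N$. Near a common temperature $T$,
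\[
\frac2\gamma+\frac{2\gamma}{P}\ \le\ \frac{T_L-T_R}{\Phi_N}\ \le\ \frac2\gamma+\frac{2\gamma}{P}+\frac{4\gamma T}{P^2}
\]
up to an error $O(|T_L-T_R|)$ that is uniform in $N$. The proof combines estimates for the boundary spectral measures of the Jacobi matrix with an entropy inequality. The latter also shows that the resistance of a polynomial Fermi--Pasta--Ulam--Tsingou chain, in linear response, is at most linear in $N$.
\end{abstract}

\section{Introduction}

The lattice of M. Toda \cite{To} is a chain of unit masses with exponential repulsion between neighbors. If $p_n$ is the momentum of particle $n$ and $r_n$ is its signed distance to particle $n+1$, the equations of motion are
\begin{equation}
\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=A_{n-1}-A_n,\qquad A_n=e^{-r_n}.
\label{toda}
\end{equation}
Flaschka \cite{Fl} found that the Jacobi matrix with diagonal entries $p_n$ and off-diagonal entries $a_n=\sqrt{A_n}$ moves isospectrally.

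At positive temperature these entries are unbounded, and this case has received much recent attention. Kotani, Xu and Zhang \cite{KXZ} constructed the flow on $\mathbb Z$ for data growing like a power smaller than one. Let $\mathcal Q$ be the set of two-sided data whose right and left half-line spectral measures have exponential moments of every order. Zhang \cite[Theorem 1]{Zh} proved that \eqref{toda} has a classical solution for all real times exactly when the initial datum is in $\mathcal Q$, and that this solution is unique and stays in $\mathcal Q$. For random data, Aggarwal \cite{Ag} and Aggarwal and Nicoletti \cite{AN1,AN2} obtained the effective velocities, the fluctuations and the hydrodynamic limit.

These results concern the isolated lattice. Heat conduction is measured on an open one, whose ends are kept at different temperatures. For a potential $V$ and $N\ge2$, the standard model is
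\begin{equation}
\begin{aligned}
\mathrm dr_n&=(p_{n+1}-p_n)\,\mathrm dt, && 1\le n<N,\\
\mathrm dp_n&=\bigl(V'(r_n)-V'(r_{n-1})\bigr)\,\mathrm dt, && 1<n<N,\\
\mathrm dp_1&=\bigl(V'(r_1)-\gamma p_1\bigr)\,\mathrm dt+\sqrt{2\gamma T_L}\,\mathrm dB_L,\\
\mathrm dp_N&=\bigl(-V'(r_{N-1})-\gamma p_N\bigr)\,\mathrm dt+\sqrt{2\gamma T_R}\,\mathrm dB_R,
\end{aligned}
\label{sde}
\end{equation}
with $\gamma>0$ and independent Brownian motions $B_L,B_R$. The \textbf{Toda chain at pressure $P>0$} is the case
\[
V(r)=e^{-r}+Pr .
\]
Its interior particles obey \eqref{toda}, and its two ends are pushed inward by the force $P$. Under a stationary measure of \eqref{sde}, the \textbf{heat current} is the mean power supplied by the left bath,
\[
\Phi_N=\gamma\bigl(T_L-\E p_1^2\bigr).
\]
Fourier's law says that the \textbf{resistance} $(T_L-T_R)/\Phi_N$ is proportional to $N$. Finding its true growth for a nonlinear chain is a long-standing problem; see \cite{BLR,LLP,Dh}.

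The harmonic chain was solved by Rieder, Lebowitz and Lieb \cite{RLL} and by Nakazawa \cite{Na}. With free ends and spring constant $P$, its resistance tends to
\begin{equation}
R_0=\frac2\gamma+\frac{2\gamma}P .
\label{R0}
\end{equation}
For anharmonic chains, existence and uniqueness of the steady state were proved in \cite{EPR1,RT,Ca,CEHR}, and $\Phi_N\ne0$ in \cite{EPR2}. These theorems are for fixed $N$. They require potentials that behave at infinity like homogeneous functions of degree at least two, so they do not cover the Toda potential, which is exponential on one side and linear on the other. Because of its solitons, the Toda chain has long been expected to conduct ballistically, that is, with bounded resistance \cite{To2}. This is supported by simulations \cite{Ha,DKLS} and by bounds on equilibrium correlations of the isolated lattice \cite{Zo}.

We prove this prediction at all temperatures, pressures and couplings. As far as we know, the order in $N$ of the stationary current has not been determined before for any chain with smooth nonlinear forces and no noise in the bulk.

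\begin{theorem}\label{t1}
Fix $P,\gamma>0$ and a compact interval $I\subset(0,\infty)$. There is $C=C(P,\gamma,I)$ such that the following holds for the Toda chain, for all $N\ge2$ and all $T_L,T_R\in I$.

\smallskip\noindent
\textup{(i)} There is exactly one stationary probability measure $\pi_N$. From every initial point, the law of the solution converges to $\pi_N$ in total variation.

\smallskip\noindent
\textup{(ii)} If $\Delta=T_L-T_R\ne0$, then $\Phi_N\neq0$ and
\begin{equation}
C^{-1}\le\frac{\Delta}{\Phi_N}\le C .
\label{ballistic}
\end{equation}
Moreover, with $T=(T_L+T_R)/2$ and $R_0$ as in \eqref{R0},
\begin{equation}
R_0-C|\Delta|\le\frac{\Delta}{\Phi_N}\le R_0+\frac{4\gamma T}{P^2}+C|\Delta| .
\label{sharp}
\end{equation}

\smallskip\noindent
\textup{(iii)} The local thermometer
\[
\theta_n=P^{-1}\bigl(\Var A_n+\E[A_np_np_{n+1}]\bigr),\qquad 1\le n<N,
\]
which equals the temperature in equilibrium, does not depend on $n$.
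\end{theorem}

The two sides of \eqref{sharp} meet at low temperature. Hence the resistance tends to the harmonic value $R_0$ as $\Delta\to0$ and then $T\to0$, uniformly in the length of the chain.

Let $J$ be the $N\times N$ Jacobi matrix of the chain, and let $\sigma_1,\sigma_N$ be its spectral measures at the first and last site. Theorem \ref{t1} rests on the following estimates.

\begin{theorem}\label{t2}
In the setting of Theorem \ref{t1}, for every integer $k\ge1$ there is $C_k=C_k(P,\gamma,I)$ such that, under $\pi_N$,
\[
\E\int_\R\lambda^{2k}(\sigma_1+\sigma_N)(\mathrm d\lambda)\le C_k,
\qquad
\E\bigl[A_n^{k+1}+A_n(p_n^{2k}+p_{n+1}^{2k})\bigr]\le C_k
\]
for all $1\le n<N$. In addition,
\[
\E\sum_{n=1}^Np_n^4\le CN,\qquad \E\Bigl(\sum_{n=1}^{N-1}|r_n|\Bigr)^2\le CN^2 .
\]
\end{theorem}

The baths destroy the conservation of $\tr J^{2k}$, but only through rank one perturbations at the two ends. Adding a boundary moment to the trace produces a function whose drift is negative whenever $\sigma_1$ or $\sigma_N$ has a large moment, with constants independent of $N$. Positivity of the currents of the odd traces carries this information into the bulk. The lower bound on $\Phi_N$ then comes from the cubic conservation law. Its current has the same mean at every site, and in equilibrium that mean is $P(P+T)$. If $\Phi_N$ were small, the entropy production would be small, each end would be close to equilibrium with its own bath, and the two ends would give different values.

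Two further results follow. The first concerns the limit $N\to\infty$.

\begin{theorem}\label{t3}
Let $T_L\ne T_R$. The laws of the Toda chain under $\pi_N$, seen from a uniformly chosen site, are tight. Every limit $\nu$ is concentrated on $\mathcal Q$, is invariant under the shift and under the Toda flow, and satisfies
\[
\nu(p_0)=0,\qquad \nu(A_0)=P,\qquad \frac{\nu(A_0p_0)}{T_L-T_R}\ge C^{-1}.
\]
In particular, $\nu$ is not a thermal Gibbs state.
\end{theorem}

The second needs no integrability. It gives the lower bound on the current predicted by Fourier's law for the Fermi--Pasta--Ulam--Tsingou (FPUT) chain near equilibrium. We know of no earlier lower bound for this chain that is polynomial in $1/N$.

\begin{theorem}\label{t4}
Let $V$ be a polynomial of even degree at least four with positive leading coefficient. Then \eqref{sde} has stationary probability measures for all $N\ge2$ and $T_L,T_R>0$. For any choice of them, $\Phi_N$ has the sign of $T_L-T_R$ when $T_L\ne T_R$, and
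\[
\limsup_{\substack{T_L,T_R\to T\\ T_L\ne T_R}}\frac{T_L-T_R}{\Phi_N}\le\frac{2N}{\gamma}+\frac{2\gamma(N-1)}{T}\,v(T),
\qquad T>0,
\]
where $v(T)$ is the variance of the probability density proportional to $e^{-V(r)/T}$.
\end{theorem}

Section 2 contains the facts on Jacobi matrices, stationary measures and entropy production that we need. Section 3 proves Theorem \ref{t2} and Theorem \ref{t1}(i). The heat current is estimated in Section 4, which completes Theorem \ref{t1} and proves Theorems \ref{t3} and \ref{t4}.

We also point out what is not proved. We do not show that $\Phi_N$ converges, or that the kinetic temperature $\E p_n^2$ is flat in the bulk, and we do not treat fixed walls. The bound in Theorem \ref{t4} is not expected to be sharp, since the resistance of the FPUT chain is believed to grow like a power of $N$ smaller than one \cite{LLP,Dh}.

\subsection*{Conventions}
The letters $\alpha,\beta$ range over the two end sites $\{1,N\}$. We write $T_1=T_L$, $T_N=T_R$ and $\partial_\alpha=\partial/\partial p_\alpha$. For the finite chain we put $a_0=a_N=A_0=A_N=0$. The energy, the length and the generator of \eqref{sde} are
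\[
H=\sum_{n=1}^N\frac{p_n^2}2+\sum_{n=1}^{N-1}V(r_n),\qquad
\ell=\sum_{n=1}^{N-1}r_n,\qquad
\cL=\cX+\gamma\sum_\alpha\bigl(T_\alpha\partial_\alpha^2-p_\alpha\partial_\alpha\bigr).
\]
Here $\cX$ is the vector field of \eqref{sde} with $\gamma=0$. It is divergence free on $\R^{2N-1}$, and $\cX H=0$. For the Toda chain,
\[
\cX=\cT+P(\partial_1-\partial_N),
\]
where $\cT$ is the vector field of \eqref{toda} with $A_0=A_N=0$. In statements about the Toda chain, $C$, $C_k$ and the constants in $O(\cdot)$ depend only on $P,\gamma,I$ and on $k$ if it is present. Dependence on $N$ is always indicated.

\section{Preliminaries}

\subsection{Finite Jacobi matrix}
Let $B$ be the skew-symmetric tridiagonal matrix with $B_{n+1,n}=a_n/2$. Then $\cT J=[B,J]$, and hence $\cT J^m=[B,J^m]$. The diagonal entries of this equation are the local conservation laws
\begin{equation}
\cT(J^m)_{nn}=j^{(m)}_{n-1}-j^{(m)}_n,\qquad j_n^{(m)}=a_n(J^m)_{n,n+1},
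\label{cons}
\end{equation}
with $j^{(m)}_0=j^{(m)}_N=0$. Thus $\cT\tr J^m=0$. At the two ends, \eqref{cons} becomes
\begin{equation}
\begin{aligned}
\cT(J^m)_{11}&=p_1(J^m)_{11}-(J^{m+1})_{11},\\
\cT(J^m)_{NN}&=(J^{m+1})_{NN}-p_N(J^m)_{NN}.
\end{aligned}
\label{ends}
\end{equation}
The derivative $\partial_\beta J$ is the projection onto $\delta_\beta$, so
\begin{equation}
\partial_\beta\tr J^m=m(J^{m-1})_{\beta\beta},\qquad
\partial_\beta(J^m)_{nn'}=\sum_{l+l'=m-1}(J^l)_{n\beta}(J^{l'})_{\beta n'} .
\label{der}
\end{equation}
Put
\[
\omega_{2k}=\sum_\alpha(J^{2k})_{\alpha\alpha}=\int_\R\lambda^{2k}(\sigma_1+\sigma_N)(\mathrm d\lambda).
\]
Since the $\sigma_\alpha$ are probability measures, the Cauchy--Schwarz and H\"older inequalities give
\begin{equation}
|(J^l)_{\alpha\beta}|\le\omega_{2k}^{l/2k}\quad(0\le l\le2k),\qquad
\|J^l\delta_\alpha\|\le\omega_{2k}^{l/2k}\quad(0\le l\le k).
\label{holder}
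\end{equation}

The next lemma uses the positivity of complete homogeneous polynomials of even degree \cite{Hu}. The idea of applying it to the path expansion of a matrix power is taken from \cite[Section 2.1]{Zh}.

\begin{lemma}\label{lpos}
For $k\ge1$ and $1\le n<N$,
\[
j_n^{(2k+1)}\ge A_n^{k+1}+\tfrac12A_n\bigl(p_n^{2k}+p_{n+1}^{2k}\bigr).
\]
\end{lemma}

\begin{proof}
Let $h_d(x_0,\dots,x_l)$ be the sum of all monomials of degree $d$. Group the terms of $(J^{2k+1})_{n,n+1}$ according to their off-diagonal steps. A nearest-neighbor path $n=i_0,\dots,i_l=n+1$ contributes
\[
J_{i_0i_1}\cdots J_{i_{l-1}i_l}\,h_{2k+1-l}(p_{i_0},\dots,p_{i_l}).
\]
Its length $l$ is odd, so $d=2k+1-l$ is even. If $e_0,\dots,e_l$ are independent exponential variables of mean one, then $d!\,h_d(x)$ is the expectation of $(\sum x_ie_i)^d$. Hence every path contributes a nonnegative amount. Keep only the path with one step and the path which crosses the bond $(n,n+1)$ exactly $2k+1$ times. This gives
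\[
j_n^{(2k+1)}\ge A_nh_{2k}(p_n,p_{n+1})+A_n^{k+1}.
\]
It remains to see that $h_{2k}(x,y)\ge\frac12(x^{2k}+y^{2k})$. This is clear if $xy\ge0$. If $xy<0$, it follows from $h_{2k}(x,y)=(|x|^{2k+1}+|y|^{2k+1})/(|x|+|y|)$.
\end{proof}

We need the cubic conservation law in a form that includes the baths. Define
\[
F_n=\tfrac13p_n^3+p_n(A_{n-1}+A_n)\qquad(1\le n\le N),
\]
and
\[
\begin{aligned}
K_0&=(P-\gamma p_1)(p_1^2+A_1)+2\gamma T_Lp_1,\\
K_n&=A_n^2+A_np_np_{n+1}\qquad(1\le n<N),\\
K_N&=(P+\gamma p_N)(p_N^2+A_{N-1})-2\gamma T_Rp_N .
\end{aligned}
\]
Using $\cT A_n=A_n(p_n-p_{n+1})$ and $\partial F_n/\partial p_n=p_n^2+A_{n-1}+A_n$, one checks that for the Toda chain
\begin{equation}
\cL F_n=K_{n-1}-K_n,\qquad 1\le n\le N .
\label{cubic}
\end{equation}

\subsection{Stationary measures}
In the rest of Section 2, $V$ is either the Toda potential or a polynomial as in Theorem \ref{t4}. In both cases $H$ has compact sublevel sets, and
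\begin{equation}
\cL H=\gamma\sum_\alpha(T_\alpha-p_\alpha^2)\le\gamma(T_L+T_R).
\label{LH}
\end{equation}
Therefore \eqref{sde} does not explode and defines a Feller semigroup $P_t$. We have
\begin{equation}
[\partial_{p_n},\cX]=\partial_{r_{n-1}}-\partial_{r_n},\qquad
[\partial_{r_n},\cX]=V''(r_n)(\partial_{p_n}-\partial_{p_{n+1}}),
\label{brackets}
\end{equation}
where $\partial_{r_0}=\partial_{r_N}=0$. For the Toda chain $V''$ never vanishes. For a polynomial, further brackets with $\partial_{r_n}$ replace $V''$ by a nonzero constant. Starting from $\partial_1$, we thus obtain all coordinate directions, and friction does not change this. By H\"ormander's theorem \cite{Ho}, every probability measure annihilated by $\cL^*$ has a smooth density. The transition probabilities also have densities, smooth in both points \cite{IK}.

\begin{lemma}\label{llyap}
Let $U$ be smooth and bounded below, let $g\ge0$ be continuous, and suppose that $\cL U\le K-g$ for a constant $K\geq0$. Then $\E g\le K$ under every stationary probability measure. If $g$ has compact sublevel sets, such a measure exists.
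\end{lemma}

\begin{proof}
It\^o's formula, stopped at the exit times of sublevel sets of $H$, gives
\[
\frac1t\int_0^tP_sg(x)\,\mathrm ds\le K+\frac{U(x)-\inf U}{t}.
\]
Replace $g$ by $\min(g,M)$ on the left, integrate the left side against the stationary measure, and let $t\to\infty$ using Fatou's lemma for bounded functions. Then let $M\to\infty$. The last assertion is the Krylov--Bogoliubov theorem.
\end{proof}

\begin{definition}
A \emph{steady density} is a smooth probability density $\rho$ on $\R^{2N-1}$ with $\cL^*\rho=0$ and $\int H^2\rho<\infty$. Integration against it is denoted by $\E$.
\end{definition}

Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The functions $\chi_M=\chi(H/M)$ have compact support. By \eqref{LH}, for $M\ge1$,
\begin{equation}
|\cL\chi_M|\le\frac CM(1+p_1^2+p_N^2),\qquad |\partial_\alpha\chi_M|\le\frac CM|p_\alpha| .
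\label{cutoff}
\end{equation}

\begin{lemma}\label{lid}
Let $\rho$ be a steady density and $F$ a smooth function. If $\cL F$, $(1+p_1^2+p_N^2)F$ and $p_\alpha\partial_\alpha F$ are integrable, then $\E\cL F=0$.
\end{lemma}

\begin{proof}
We have
\[
0=\E\cL(\chi_MF)=\E\Bigl[\chi_M\cL F+F\cL\chi_M+2\gamma\sum_\alpha T_\alpha\partial_\alpha F\,\partial_\alpha\chi_M\Bigr].
\]
Let $M\to\infty$ and use \eqref{cutoff}.
\end{proof}

The choice $F=H$ gives the energy balance
\begin{equation}
\E p_1^2=T_L-\Phi_N/\gamma,\qquad \E p_N^2=T_R+\Phi_N/\gamma .
\label{balance}
\end{equation}

\subsection{Entropy production}
The relation between the heat current and the entropy production is classical \cite{EPR2}. It has been used to control the boundary of chains with bulk noise \cite{BO}, and to bound currents by the Cauchy--Schwarz inequality \cite{DS}. We prove the form that we need, without assuming that the entropy is finite.

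\begin{lemma}\label{lent}
Let $\rho$ be a steady density, and put $\xi_\alpha=p_\alpha+T_\alpha\partial_\alpha\log\rho$ on $\{\rho>0\}$. Then
\begin{equation}
\frac{\E\xi_1^2}{T_L}+\frac{\E\xi_N^2}{T_R}\le\frac{\Phi_N(T_L-T_R)}{\gamma T_LT_R}.
\label{entropy}
\end{equation}
If $F$ is smooth, $\E F^2<\infty$ and $\E|\partial_\alpha F|<\infty$, then
\begin{equation}
\E[p_\alpha F]=T_\alpha\E[\partial_\alpha F]+\E[\xi_\alpha F].
\label{stein}
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta:(0,\infty)\to[0,1]$ be continuous with compact support. Define $\Psi$ by $\Psi(0)=\Psi'(0)=0$ and $\Psi''(u)=\zeta(u)/u$. Then
\[
0\le\Psi(u)\le C_\zeta u,\qquad u\Psi'(u)-\Psi(u)=\int_0^u\zeta\le u .
\]
Since $\cL^*=-\cX+\gamma\sum_\alpha(T_\alpha\partial_\alpha^2+p_\alpha\partial_\alpha)+2\gamma$ and $\cL^*\rho=0$,
\[
\cL^*\Psi(\rho)=\gamma\Psi''(\rho)\sum_\alpha T_\alpha(\partial_\alpha\rho)^2-2\gamma\bigl(\rho\Psi'(\rho)-\Psi(\rho)\bigr).
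\]
Integrate against $\chi_M$. The left side gives $\int\Psi(\rho)\cL\chi_M$, which tends to zero by \eqref{cutoff}. Letting $M\to\infty$ and then $\zeta\uparrow1$, we obtain
\begin{equation}
\sum_\alpha T_\alpha\E(\partial_\alpha\log\rho)^2\le2 .
\label{fisher}
\end{equation}

The gradient of $\rho$ vanishes where $\rho=0$. Hence, for $F$ as in the statement, both $F\rho$ and $\partial_\alpha(F\rho)$ are Lebesgue integrable. The integral of the latter is zero, which is \eqref{stein}. The case $F=p_\alpha$ gives $\E[p_\alpha\partial_\alpha\log\rho]=-1$, so
\[
\frac{\E\xi_\alpha^2}{T_\alpha}=\frac{\E p_\alpha^2}{T_\alpha}-2+T_\alpha\E(\partial_\alpha\log\rho)^2 .
\]
Summing over $\alpha$ and using \eqref{fisher} and \eqref{balance} proves \eqref{entropy}.
\end{proof}

\section{Moments of the boundary spectral measures}
Throughout this section $V$ is the Toda potential. We construct Lyapunov functions whose drifts have the correct size in $N$. They give the steady state and Theorem \ref{t2} at the same time.

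\begin{lemma}\label{lW}
For $k\ge1$, the function
\[
W_k=\frac1{2k}\tr J^{2k}+\gamma\bigl((J^{2k-1})_{11}-(J^{2k-1})_{NN}\bigr)
\]
satisfies
\begin{equation}
W_k\ge\frac1{2k}\|J\|^{2k}-2\gamma\|J\|^{2k-1},\qquad
\cL W_k\le C_k-\frac\gamma2\omega_{2k}.
\label{W}
\end{equation}
\end{lemma}

\begin{proof}
The first inequality is immediate. By \eqref{ends} and \eqref{der}, $\cL W_k$ is a linear combination of products of corner entries $(J^l)_{\alpha\beta}$; note that $p_\alpha=J_{\alpha\alpha}$ is such an entry. The number of terms and their coefficients are bounded independently of $N$. Call the sum of the exponents $l$ the degree of a product. The operator $\partial_\beta$ lowers the degree by one, and $p_\beta\partial_\beta$ preserves it.

Terms of degree $2k$ therefore come from only two sources. Friction acting on the trace gives
\[
-\gamma\sum_\alpha p_\alpha(J^{2k-1})_{\alpha\alpha}.
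\]
By \eqref{ends}, $\cT$ acting on the two boundary moments gives
\[
\gamma\sum_\alpha\bigl(p_\alpha(J^{2k-1})_{\alpha\alpha}-(J^{2k})_{\alpha\alpha}\bigr).
\]
The sum of these is $-\gamma\omega_{2k}$. All other terms have degree at most $2k-1$. By \eqref{holder} they are $O(1+\omega_{2k}^{1-1/2k})$, and Young's inequality finishes the proof.
\end{proof}

\begin{definition}
A smooth function $U$ is \emph{admissible} if $U\ge-C'(1+\|J\|)^m$ for some $C'$ and $m$, which may depend on $N$. For a continuous function $g\ge0$ and a constant $K\geq0$, we write $g\preceq K$ if $\cL U\le K-g$ for some admissible $U$.
\end{definition}

Relations $g\preceq K$ can be added and multiplied by positive numbers, and $g$ may be decreased. If $f\preceq K$ and $\cL U\le f-g$ for an admissible $U$, then $g\preceq K$. Lemma \ref{lW} gives
\begin{equation}
\omega_{2k}\preceq C_k .
\label{omega}
\end{equation}

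\begin{lemma}\label{ladm}
Suppose that $g\preceq K$. For every $\delta>0$ there is a smooth $U\ge0$ with $\cL U\le K+\delta-g$. In particular, $\E g\le K$ under every stationary probability measure.
\end{lemma}

\begin{proof}
Let $U_0$ be admissible with exponent $m$ and $\cL U_0\le K-g$, and choose $2k>m$. By \eqref{W}, for every $\varepsilon>0$ the function $U_0+\varepsilon W_k$ is bounded below, and its drift is at most $K+\varepsilon C_k-g$. Take $\varepsilon$ small and add a constant. The last assertion follows from Lemma \ref{llyap} as $\delta\to0$.
\end{proof}

We now move from the boundary to an arbitrary bond.

\begin{lemma}\label{lbond}
For $k\ge1$ and $1\le n<N$,
\[
A_n^{k+1}+A_n(p_n^{2k}+p_{n+1}^{2k})\preceq C_k .
\]
\end{lemma}

\begin{proof}
Put $m=2k+1$. Let $\Pi_n$ be the projection onto the first $n$ sites, and let $U=\tr(\Pi_nJ^m)$, which is admissible. By \eqref{cons}, $\cT U=-j_n^{(m)}$. By \eqref{der},
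\[
\begin{aligned}
\partial_\alpha U&=\sum_{l+l'=m-1}\langle J^l\delta_\alpha,\Pi_nJ^{l'}\delta_\alpha\rangle,\\
\partial_\alpha^2U&=2\sum_{l+l'+l''=m-2}(J^{l''})_{\alpha\alpha}\langle J^l\delta_\alpha,\Pi_nJ^{l'}\delta_\alpha\rangle .
\end{aligned}
\]
Since $\|\Pi_n\|=1$, \eqref{holder} shows that $\partial_\alpha U$, $p_\alpha\partial_\alpha U$ and $\partial_\alpha^2U$ are all $O(1+\omega_{2m})$. Hence
\[
\cL U\le C_k(1+\omega_{2m})-j_n^{(m)} .
\]
Now apply \eqref{omega} and Lemma \ref{lpos}.
\end{proof}

In Lemma \ref{lbond} the momenta are weighted by $A_n$, so it says nothing about particles which are far from their neighbors. These are controlled by a virial identity, together with an estimate of Morawetz type in which the cubic density is weighted by position.

\begin{lemma}\label{lbulk}
We have
\[
\frac{\ell^2}N+\sum_{n=1}^Np_n^4\preceq CN .
\]
\end{lemma}

\begin{proof}
Let
\[
D=N(1+\omega_6)+\sum_{n=1}^{N-1}\bigl(A_n^4+A_n(p_n^4+p_{n+1}^4)\bigr).
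\]
By \eqref{omega} and Lemma \ref{lbond}, $D\preceq CN$. Let $x_n=r_1+\dots+r_{n-1}$, so that $x_1=0$, $x_N=\ell$ and $\cL x_n=p_n-p_1$. We shall use the elementary bounds
\begin{equation}
|r_n|A_n\le a_n(1+A_n),\qquad \sum_n|r_n|\le\ell+2\sum_nA_n .
\label{elem}
\end{equation}
They follow from $|r|e^{-r/2}\le1+e^{-r}$ and $|r|\le r+2e^{-r}$.

\medskip\noindent
\textit{1. The momenta.}
Put $M=\sum_nx_nF_n$. By \eqref{cubic} and summation by parts,
\[
\cL M=\sum_{n=1}^N(p_n-p_1)F_n+\sum_{n=1}^{N-1}r_nK_n-\ell K_N .
\]
We have $p_nF_n\ge p_n^4/3$, and Young's inequality gives
\[
|p_1F_n|\le\tfrac1{12}p_n^4+C(p_1^4+A_{n-1}^2+A_n^2).
\]
By \eqref{elem},
\[
|r_nK_n|\le a_n(1+A_n)(A_n+|p_np_{n+1}|)\le C\bigl(1+A_n^4+A_n(p_n^4+p_{n+1}^4)\bigr).
\]
Since $p_N^2+A_{N-1}=(J^2)_{NN}$, \eqref{holder} gives $K_N^2\le C(1+\omega_6)$, and also $p_\alpha^4\le1+\omega_6$. Consequently, for every $\eta\in(0,1)$,
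\begin{equation}
\cL(-M)\le-\frac14\sum_np_n^4+\eta\frac{\ell^2}N+\frac C\eta D .
\label{morawetz}
\end{equation}

\medskip\noindent
\textit{2. The length.}
Put $S=\sum_n(x_n-\ell/2)p_n$ and $\bar p=(p_1+p_N)/2$. Summation by parts gives
\[
\cL S=\sum_n(p_n-\bar p)p_n+\sum_nr_nA_n-P\ell-\frac\gamma2\ell(p_N-p_1).
\]
As $\cL\ell=p_N-p_1$, the friction term cancels for $Z=\ell S+\gamma\ell^3/6$:
\[
\cL Z=-P\ell^2+\ell\Bigl(\sum_n(p_n-\bar p)p_n+\sum_nr_nA_n\Bigr)+(p_N-p_1)S .
\]
Let
\[
Y=N(1+p_1^2+p_N^2)+\sum_np_n^2+\sum_nA_n^2 .
\]
By \eqref{elem}, the expression in large parentheses is $O(Y)$. Since $|x_n-\ell/2|\le\frac12\sum_i|r_i|$, the last term is $O((|\ell|+Y)Y)$. Hence $\cL Z\le-\frac P2\ell^2+CY^2$. The Cauchy--Schwarz inequality gives $Y^2\le CN(D+\sum p_n^4)$. Thus there is a constant $C_*=C_*(P,\gamma,I)$, which we may take larger than $P$, such that
\begin{equation}
\cL(Z/N)\le-\frac P2\frac{\ell^2}N+C_*\sum_np_n^4+C_*D .
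\label{virial}
\end{equation}

\medskip\noindent
\textit{3. Combination.}
Let $U=Z/N-8C_*M$, and take $\eta=P/(32C_*)$ in \eqref{morawetz}. Adding \eqref{virial}, we get
\[
\cL U\le CD-\frac P4\frac{\ell^2}N-C_*\sum_np_n^4 .
\]
Since $D\preceq CN$, it only remains to check that $U$ is admissible. We have $|p_n|,a_n\le\|J\|$, and \eqref{elem} gives $|x_n|\le|\ell|+2N\|J\|^2$. So, with a constant $C'$ depending on $N$,
\[
U\ge\frac{\gamma}{6N}\ell^3-C'(1+\ell^2)(1+\|J\|)^5 .
\]
If $\ell\ge0$, Young's inequality bounds the right side from below by a polynomial in $\|J\|$. If $\ell<0$, the same is true because $|\ell|\le2N\|J\|^2$ by \eqref{elem}.
\end{proof}

\begin{proof}[Proof of existence and uniqueness]
By Lemmas \ref{lbond} and \ref{lbulk},
\[
g=\frac{\ell^2}N+\sum_np_n^4+\sum_nA_n^2\preceq CN .
\]
By \eqref{elem}, $g$ has compact sublevel sets. Lemma \ref{ladm} therefore provides a smooth $U\ge0$ with $\cL U\le-1$ outside a compact set.

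We use the following criterion of Meyn and Tweedie \cite[Theorems 4.2 and 5.1]{MT}. Suppose that a nonexplosive diffusion has such a function $U$, and that for every compact set $\mathcal K$ there are an integer $t$ and a nonzero measure $\mu$ with $P_t(x,\cdot)\ge\mu$ for all $x\in\mathcal K$. Then it has a unique stationary probability measure, and $P_t(x,\cdot)$ converges to it in total variation for every $x$.

To verify the second condition, let $x_*$ be the point with $p_n=0$ and $A_n=P$ for all $n$. It is the unique minimizer of $H$. Along \eqref{sde} with the noise removed, $\dot H=-\gamma(p_1^2+p_N^2)$. If $p_1$ vanishes identically on an orbit, then so do $A_1-P$, $p_2$, $A_2-P$, and so on, and the orbit is $x_*$. By LaSalle's principle every orbit tends to $x_*$. Since $H$ is monotone along orbits, the convergence is uniform on compact sets.

The noise is additive, and Brownian paths stay small on a given time interval with positive probability. Hence, for every neighborhood $O$ of $x_*$ and all large $t$,
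\[
\inf_{x\in\mathcal K}P_t(x,O)>0 .
\]
By continuity of the transition density, we can choose $O$ and an open ball $O'$ such that the density of $P_1(x,\cdot)$ is bounded below on $O'$, uniformly for $x\in O$. Then $P_{t+1}(x,\cdot)$ dominates a positive multiple of Lebesgue measure on $O'$ for all $x\in\mathcal K$. This proves Theorem \ref{t1}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Apply Lemma \ref{ladm} to \eqref{omega} and to Lemmas \ref{lbond} and \ref{lbulk}. The bound on $\sum|r_n|$ follows from those on $\ell$ and $A_n$ by \eqref{elem}.
\end{proof}

\section{The heat current}
Theorem \ref{t2} shows that $\pi_N$ has a steady density. It also shows that $r_n\in L^2$ and $p_n\in L^4$, and that $p_1$, $p_N$ and $A_n$ have all moments bounded uniformly in $N$. By H\"older's inequality, Lemma \ref{lid} applies to each of
\[
r_n,\quad p_n,\quad A_n,\quad p_n^2,\quad F_n,\quad p_1A_1 .
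\]
We begin with an exact formula, which expresses the deviation from the harmonic current through the skewness of the two end momenta.

\begin{lemma}\label{lexact}
Under $\pi_N$,
\begin{equation}
\E p_n=0,\qquad \E A_n=P,\qquad \E[A_np_n]=\E[A_np_{n+1}]=\Phi_N,
\label{means}
\end{equation}
where $1\le n\le N$ in the first identity and $1\le n<N$ in the others. Moreover, $\E K_n$ does not depend on $n$, and $\mu_\alpha=\E p_\alpha^3$ satisfies
\begin{equation}
\Delta=R_0\Phi_N+\frac\gamma P(\mu_1+\mu_N).
\label{exact}
\end{equation}
\end{lemma}

\begin{proof}
From $\E\cL r_n=0$, all $\E p_n$ are equal. They vanish because $\cL\sum p_n=-\gamma(p_1+p_N)$. Then $\E\cL p_n=0$ gives $\E A_n=P$.

Next,
\[
\cL(p_1^2/2)=p_1(P-A_1)+\gamma(T_L-p_1^2),
\]
so $\E[A_1p_1]=\Phi_N$. The identities $\cL A_n=A_n(p_n-p_{n+1})$ and, for $1<n<N$, $\cL(p_n^2/2)=p_n(A_{n-1}-A_n)$ carry this along the chain. This proves \eqref{means}.

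By \eqref{cubic}, $\E K_0=\E K_1=\dots=\E K_N$. By \eqref{balance} and \eqref{means},
\[
\begin{aligned}
\E K_0&=P(P+T_L-\Phi_N/\gamma)-\gamma\Phi_N-\gamma\mu_1,\\
\E K_N&=P(P+T_R+\Phi_N/\gamma)+\gamma\Phi_N+\gamma\mu_N .
\end{aligned}
\]
Equating the two lines gives \eqref{exact}.
\end{proof}

\begin{proof}[Proof of the flat profile]
By \eqref{means}, $\theta_n=(\E K_n-P^2)/P$, which does not depend on $n$. If $T_L=T_R=T$, the stationary measure is proportional to $e^{-H/T}$. The momenta are then centered and independent of each other and of the $A_n$, and $A_n$ has the gamma law with mean $P$ and variance $PT$. Thus $\theta_n=T$. This proves Theorem \ref{t1}(iii).
\end{proof}

\begin{proof}[Proof of the bounds on the current]
Write $\Phi=\Phi_N$, and let $\Delta\ne0$. From \eqref{stein}, \eqref{balance} and \eqref{means} we obtain $\E\xi_\alpha=0$ and
\begin{equation}
\begin{aligned}
\E[\xi_1p_1]&=-\Phi/\gamma,&\E[\xi_1A_1]&=\Phi,&\E[\xi_1p_1^2]&=\mu_1,\\
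\E[\xi_Np_N]&=\Phi/\gamma,&\E[\xi_NA_{N-1}]&=\Phi,&\E[\xi_Np_N^2]&=\mu_N .
\end{aligned}
\label{pairings}
\end{equation}

\medskip\noindent
\textit{1. Arbitrary temperatures.}
By \eqref{entropy}, $G=\Phi/\Delta$ is nonnegative and $\E\xi_\alpha^2\le CG\Delta^2$. The Cauchy--Schwarz inequality in \eqref{pairings}, together with Theorem \ref{t2}, gives
\[
|\Phi|+|\mu_1|+|\mu_N|\le C\sqrt G\,|\Delta| .
\]
The bound on $|\Phi|$ says that $G\le C\sqrt G$, so $G$ is bounded above. The bound on $\mu_\alpha$ and \eqref{exact} give
\[
1\le R_0G+C\sqrt G,
\]
so $G$ is bounded below by a positive constant. This proves \eqref{ballistic}. It also shows that $\Phi$, $\mu_\alpha$ and $(\E\xi_\alpha^2)^{1/2}$ are $O(|\Delta|)$.

\medskip\noindent
\textit{2. The covariance at the boundary.}
Let $\Gamma$ be the covariance matrix of $(p_1,A_1,p_1^2)$. We claim that
\begin{equation}
\Gamma=\Gamma_0+O(|\Delta|),\qquad \Gamma_0=\operatorname{diag}(T,PT,2T^2).
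\label{gram}
\end{equation}
Its first row is $(T_L-\Phi/\gamma,\Phi,\mu_1)$. By \eqref{stein},
\[
\E p_1^4=3T_L\E p_1^2+\E[\xi_1p_1^3],\qquad
\E[p_1^2A_1]=T_LP+\E[\xi_1p_1A_1].
\]
Finally,
\[
\cL(p_1A_1)=A_1(P-A_1-\gamma p_1)+p_1A_1(p_1-p_2).
\]
Taking the mean and applying \eqref{stein} to $F=A_1(p_1-p_2)$, we find
\[
\Var A_1=T_LP-\gamma\Phi+\E[\xi_1A_1(p_1-p_2)].
\]
In these three formulas, the factor multiplying $\xi_1$ is bounded in $L^2$ by Theorem \ref{t2}; for the last one, use $2A_1^2p_2^2\le A_1^3+A_1p_2^4$. Step 1 now gives \eqref{gram}.

\medskip\noindent
\textit{3. The explicit bounds.}
Let $u$ be the centered version of $(p_1,A_1,p_1^2)$. By \eqref{pairings}, $w=\E[\xi_1u]$ equals $(-\Phi/\gamma,\Phi,\mu_1)$. Put $f=w\cdot\Gamma_0^{-1}u$ and $s=w\cdot\Gamma_0^{-1}w$. Then $\E[\xi_1f]=s$, and $\E f^2\le(1+C|\Delta|)s$ by \eqref{gram}. The Cauchy--Schwarz inequality gives
\[
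s=\frac{\Phi^2}{\gamma^2T}+\frac{\Phi^2}{PT}+\frac{\mu_1^2}{2T^2}\le(1+C|\Delta|)\,\E\xi_1^2 .
\]
The reflection $p_n\mapsto-p_{N+1-n}$, $r_n\mapsto r_{N-n}$ exchanges the baths, so the same inequality holds with $\mu_N$ and $\xi_N$. Add the two. On the right use \eqref{entropy}, and on the left use \eqref{exact} and $\mu_1^2+\mu_N^2\ge\frac12(\mu_1+\mu_N)^2$. The result is
\[
\frac{R_0\Phi^2}{\gamma T}+\frac{P^2(\Delta-R_0\Phi)^2}{4\gamma^2T^2}\le(1+C|\Delta|)\frac{\Phi\Delta}{\gamma T}.
\]
Put $y=\Delta/\Phi-R_0$ and $R_1=4\gamma T/P^2$. Multiplying by $\gamma T/\Phi^2$ and using \eqref{ballistic}, we get
\[
\frac{y^2}{R_1}\le y+C|\Delta| .
\]
Hence $-C|\Delta|\le y\le R_1+C|\Delta|$, which is \eqref{sharp}.
\end{proof}

Together with the existence and uniqueness proved in Section 3, the last two proofs establish Theorem \ref{t1}.

\bigskip
\begin{proof}[Proof of Theorem \ref{t3}]
Take the stationary solution of \eqref{sde} for $t\in\R$, and an independent site $n_N$ uniform in $\{1,\dots,N\}$. For $n\in\mathbb Z$ consider the path
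\[
t\mapsto\bigl(r_{n_N+n}(t),p_{n_N+n}(t)\bigr),
\]
replaced by zero unless $1<n_N+n<N$. For fixed $n$ the exceptional event has probability $O((1+|n|)/N)$, so this convention does not affect the limits.

By Theorem \ref{t2}, these paths are bounded in $L^1$ at each time, and their time derivatives, given by \eqref{toda}, are bounded in $L^2$. Hence the whole family is tight in $C(\R;\R^2)^{\mathbb Z}$. Every limit is stationary in $n$ and in $t$, and satisfies the integrated form of \eqref{toda}. It is therefore almost surely a classical solution for all real times.

The variables $(a_n/2,-p_n/2)$ solve the equations in the normalization of \cite{Zh}, and this change of variables preserves $\mathcal Q$. By the theorem of Zhang quoted in the introduction, the limiting solution lies in $\mathcal Q$ and is the Toda flow of its value at time zero. So the law $\nu$ of that value is invariant.

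By Theorem \ref{t2}, the variables $p_0$, $A_0$ and $A_0p_0$ seen from $n_N$ are bounded in $L^2$. Their means converge, and \eqref{means} and \eqref{ballistic} give the stated relations. In a thermal Gibbs state $A_0$ and $p_0$ are independent, which is not the case under $\nu$.
\end{proof}

We turn to the FPUT chain. The cubic conservation law is no longer available, and its role is taken by the product of the total momentum and the length. We first need moments for fixed $N$. The proof of the next lemma adapts the high energy scaling of Rey-Bellet and Thomas \cite{RT} to a chain without pinning.

\begin{lemma}\label{lfput}
Let $V$ be as in Theorem \ref{t4}, and fix $N$. Stationary probability measures exist. Under each of them, every moment of $H$ is bounded, uniformly for $T_L,T_R$ in a compact interval.
\end{lemma}

\begin{proof}
In this proof constants may depend on $N$. Add a constant to $V$ so that $H\ge1$. Let $2d\ge4$ be the degree of $V$. Let $H_0$, $\cX_0$ and $\phi_s$ be the energy, the vector field and the flow obtained by keeping only the leading term of $V$ and setting $\gamma=0$.

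Assign weights by the scaling $(r,p)\mapsto(\lambda r,\lambda^dp)$. Then $H_0$ has weight $2d$, and $\cX_0$ raises weights by $d-1$. Every term of $\cL-\cX_0$ raises weights by at most $d-2$. A function of weight $m$ which is continuous away from the origin is $O(H_0^{m/2d})$, and $H/H_0\to1$ at infinity.

Put $w=p_1^2+p_N^2$ and $\tau=H_0^{-(d-1)/2d}$. Away from the origin define the smooth functions
\[
\bar w=\frac1\tau\int_0^\tau w\circ\phi_s\,\mathrm ds,\qquad
Z=\int_0^\tau\Bigl(1-\frac s\tau\Bigr)w\circ\phi_s\,\mathrm ds .
\]
They have weights $2d$ and $d+1$, and $\cX_0Z=\bar w-w$. If $p_1$ vanishes on a time interval along an orbit of $\phi_s$, then so do $r_1,p_2,r_2,\dots$, and the orbit is the origin. By compactness of $\{H_0=1\}$ we conclude that $\bar w\ge cH_0$ with $c>0$.

Modify $Z$ near the origin so that it is smooth everywhere, and for $k\ge1$ let
\[
U=\frac{H^{k+1}}{k+1}-\gamma H^kZ .
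\]
Since $d+1\le2d-1$, both $Z$ and $(\cL-\cX_0)Z$ are $O(H^{1-1/2d})$. In particular $U$ is bounded below. By \eqref{LH}, $\cL H^k=O(H^k)$ and $\cL H^{k+1}/(k+1)=-\gamma H^kw+O(H^k)$. Also $\partial_\alpha H^k\,\partial_\alpha Z=O(H^k)$. Therefore, outside a compact set,
\[
\cL U=-\gamma H^k\bar w+O(H^{k+1-1/2d}).
\]
It follows that $\cL U\le C'-c'H^{k+1}$ everywhere, with $c'>0$. Lemma \ref{llyap} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
By Lemma \ref{lfput}, stationary measures exist, have steady densities and integrate all polynomials. Put $\Pi=\sum_np_n$ and $\tilde\ell=\ell-\E\ell$. Then
\[
\cL(\Pi\tilde\ell)=p_N(\Pi-\gamma\tilde\ell)-p_1(\Pi+\gamma\tilde\ell).
\]
The mean of this is zero. Applying \eqref{stein} to both terms gives
\[
\Delta=\E[\xi_N(\Pi-\gamma\tilde\ell)]-\E[\xi_1(\Pi+\gamma\tilde\ell)].
\]
By the Cauchy--Schwarz inequality and \eqref{entropy},
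\begin{equation}
\Delta^2\le\frac{2\Phi_N\Delta}{\gamma\min(T_L,T_R)}\bigl(\E\Pi^2+\gamma^2\Var\ell\bigr).
\label{general}
\end{equation}
In particular, $\Phi_N\Delta>0$ if $\Delta\ne0$.

Now let $T_L,T_R\to T$. By Lemma \ref{lfput}, the stationary measures converge along subsequences together with all their moments. Any limit is annihilated by $\cL^*$ with $T_L=T_R=T$, so it has a steady density $\rho$. For this density \eqref{entropy} gives $T\partial_\alpha\rho+p_\alpha\rho=0$, and then $\cL^*\rho=0$ reduces to $\cX\rho=0$. Thus $\rho e^{H/T}$ is annihilated by $\partial_1$ and $\cX$, and hence by all their brackets. By \eqref{brackets} it is constant.

So the limit is the Gibbs measure, for which $\E\Pi^2=NT$ and $\Var\ell=(N-1)v(T)$. Dividing \eqref{general} by $\Phi_N\Delta$ and passing to the limit completes the proof.
\end{proof}

\end{document}
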